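\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CD}{\mathcal D}
\newcommand{\CR}{\mathcal R}
\newcommand{\CB}{\mathcal B}
\newcommand{\Ca}{\mathcal C}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bfi}[1]{\textbf{\textit{#1}}}

\begin{document}

\title[Schr\"odinger Maps and Harmonic Spheres]{Schr\"odinger Maps and the Stability of Harmonic Spheres without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

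\begin{abstract}
We prove that every nonconstant finite energy harmonic map from $\RR^2$ to $\Sp^2$ is asymptotically stable under the Schr\"odinger map flow. The perturbations are small, smooth and localized, and no symmetry is required of them or of the harmonic map. The solution is global and splits into a nearby harmonic map and a free Schr\"odinger wave. We prove the same for all very free rational curves in compact K\"ahler manifolds.
\end{abstract}
\maketitle

\section{Introduction}

A Schr\"odinger map from the plane into a K\"ahler manifold $(M,h,J)$ is a solution $u:\RR\times\RR^2\to M$ of
\begin{equation}\tag{SM}
\p_tu=JD_j\p_ju ,
\end{equation}
where $D$ is the Levi-Civita connection pulled back by $u$. If $M$ is the round sphere this is the equation of an isotropic ferromagnet,
\[
\p_tu=u\times\Delta u .
\]
The energy $\frac12\int|\nabla u|^2dx$ is conserved and scale invariant, and the static solutions are the harmonic maps. For the sphere, those of finite energy are the rational functions of $x_1+ix_2$ or of $x_1-ix_2$.

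Much of the theory rests on an idea of Chang, Shatah and Uhlenbeck \cite{CSU}, who replaced (SM) by a system of Schr\"odinger equations for the derivatives of $u$. Nahmod, Shatah, Vega and Zeng \cite{NSVZ} showed, for targets of constant curvature, that the map can be recovered from this system even at critical regularity. Near a constant map the dynamics is now well understood. Global existence for small energy is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} for the sphere and to Li \cite{Li1} for compact targets. Sharp asymptotics for localized data are obtained in \cite{LSZ}.

Near a nonconstant harmonic map, the stability results that we know of assume that the solution is $k$-equivariant, which leaves one space variable and a two parameter family of solitons. In that class asymptotic stability was proved by Gustafson, Kang and Tsai \cite{GKT} for $k\ge4$ and by Gustafson, Nakanishi and Tsai \cite{GNT} for $k=3$. For $k=1$, Bejenaru and Tataru \cite{BT} proved instability in the energy norm and stability in a stronger norm. Blow up was constructed for $k=1$ by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{Pe}. For $k=2$, global existence near the soliton and stability in a Besov norm are due to Bejenaru, Pillai and Tataru \cite{BPT}. Perturbations without symmetry have been treated when the domain is the hyperbolic plane, whose Laplacian has a spectral gap \cite{LLOS,Li2}. On $\RR^2$ equivariance is known to hide part of the dynamics: there are moving solitary waves with less energy than any nonconstant harmonic map \cite{Wei,CH}.

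This leaves a basic question. Are the harmonic maps of the plane stable once symmetry is dropped?

We show that they all are. Let $Q:\RR^2\to\Sp^2$ be a nonconstant harmonic map of finite energy and of any degree. If $u(0)-Q$ is small in a high Sobolev norm and $\la x\ra(u(0)-Q)$ is small in $H^1$, then $u$ is global, remains close to $Q$, and
\[
u(t)=Q_++e^{itΔ}v_++o(1)\qquad\text{as }t\to\infty .
\]
Here $Q_+$ is a harmonic map with $Q_+-Q=O(|x|^{-2})$, and the error tends to zero in $L^2$ together with many derivatives. In degree one $Q_+$ is a translate of $Q$. In fact $\Sp^2$ can be replaced by any compact K\"ahler manifold $M$, and $Q$ by any holomorphic sphere for which $Q^{-1}TM$ is ample. The precise statement is Theorem \ref{main}.

The main difficulty lies at zero frequency. For a map of degree $d$ into $\Sp^2$ the linearized operator has a kernel of complex dimension $2d-1$ in $L^2$, a bounded resonance, and a resonance of size $|x|^{-1}$. A resonance of the last kind permits only logarithmic decay in time, which is far too slow for a perturbation argument based on $u-Q$. We use instead the field $\psi=\bp u$, as was done under equivariance in \cite{GKT,GNT,BT,BPT}. The proof has three ingredients.

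First, $\psi$ obeys a Schr\"odinger equation whose operator has neither an eigenvalue nor a resonance at zero, because $Q^{-1}TM$ is ample. In two dimensions such operators have local decay $t^{-1}(\log t)^{-2}$, as Murata found \cite{Mu} (see also \cite{EG}). Unlike the free rate $t^{-1}$, this is integrable. We prove a form of this decay which gains a derivative and needs only a weight slightly stronger than $|x|$.

Second, $\p_tu$ is a derivative of $\psi$. Integrable local decay of $\psi$ therefore bounds the total displacement of $u$ on compact sets, and no modulation parameters are needed.

Third, in holomorphic coordinates near $Q(\infty)$ the equation for $\psi$ is in divergence form. The extra derivative keeps the cubic self-interaction of the radiation from sending too many slow waves back to the soliton.

Section \ref{system} contains the equations for $\psi$, and section \ref{linear} the linear estimates. The stability theorem is stated and proved in section \ref{nonlinear}. In section \ref{epilogue} we apply it to spheres and other targets and say what it leaves open.

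\smallskip

Repeated indices $j$ are summed over $1,2$. We identify $x\in\RR^2$ with $x_1+ix_2$ and put $\p=\frac12(\p_1-i\p_2)$, $\bp=\frac12(\p_1+i\p_2)$. The manifold $M$ is compact, of complex dimension $n$, and isometrically embedded in $\RR^L$. Norms of maps and of vector fields along them are computed in $\RR^L$. We write $\|g\|_{H^s_\gamma}=\|\la x\ra^\gamma g\|_{H^s}$ and $L^2_\gamma=H^0_\gamma$, and we fix
\[
\sigma=\tfrac{10}9,\qquad\beta=0.51,\qquad w(t)=(2+|t|)^{1/2}\log(2+|t|).
\]
Note that $1/w\in L^2(\RR)$. Implicit constants may depend on $M$ and $Q$.

\section{The Differentiated System}\label{system}

\subsubsection*{\bfi{The antiholomorphic derivative}}
We regard $TM$ as a Hermitian vector bundle in which multiplication by $i$ is $J$. Given a map $u$, set
\[
\psi=\tfrac12(\p_1u+i\p_2u),\qquad \CD=\tfrac12(D_1-iD_2),\qquad\bar\CD=\tfrac12(D_1+iD_2).
\]
With $R$ the curvature tensor of $M$, define
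\begin{equation}\label{Hu}
H_u=-4\bar\CD\CD=4\CD^*\CD=-D_jD_j+iR(\p_1u,\p_2u).
\end{equation}
In holomorphic coordinates $z\in\CC^n$ on $M$, tangent vectors are elements of $\CC^n$ and $D_jv=\p_jv+\Gamma(z)(\p_jz,v)$. The Christoffel form $\Gamma(z)$ is complex bilinear because $M$ is K\"ahler.

\begin{proposition}
A smooth solution of \textup{(SM)} satisfies
\begin{equation}\label{psi}
\p_tu=4i\CD\psi,\qquad D_t\psi+iH_u\psi=0 .
\end{equation}
In holomorphic coordinates,
\begin{equation}\label{coord}
\psi=\bp z,\qquad\p_tz=4i\big(\p\psi+\Gamma(z)(\p z,\psi)\big).
\end{equation}
\end{proposition}

\begin{proof}
The connection is torsion free and commutes with $J$. Hence $4\CD\psi=D_j\p_ju$ and $D_t\psi=\bar\CD\p_tu$, which gives \eqref{psi}. Its first equation, written in coordinates, is \eqref{coord}.
\end{proof}

\subsubsection*{\bfi{Rational curves}}
A rational curve is a nonconstant holomorphic map $Q:\CC\PP^1=\RR^2\cup\{\infty\}\to M$. By Grothendieck's theorem $Q^{-1}TM=\mathcal O(d_1)\oplus\dots\oplus\mathcal O(d_n)$. The curve is called \emph{very free} if this bundle is ample, that is, if all $d_l\ge1$. Equivalently, the dual bundle has no holomorphic section other than zero.

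From now on $Q$ is a fixed very free curve and $H=H_Q$. This is a nonnegative self-adjoint operator on $L^2$ sections of $Q^{-1}TM$ over $\RR^2$. The next statement is the only place where ampleness is used.

\begin{proposition}\label{nores}
A bounded solution of $Hv=0$ vanishes identically.
\end{proposition}

\begin{proof}
Pairing the equation with $\varphi^2v$ gives $\|\varphi\CD v\|_{L^2}\lesssim\|\nabla\varphi\|_{L^2}\|v\|_{L^\infty}$ for real $\varphi\in C_0^\infty$. Logarithmic cutoffs then show that $\CD v=0$. Consequently the Hermitian product of any local holomorphic section with $v$ is a holomorphic function. So $v$ defines a bounded holomorphic section of the dual bundle over $\RR^2$. This section extends across $\infty$ and must be zero.
\end{proof}

\subsubsection*{\bfi{The exterior region}}
Let $p=Q(\infty)$. Choose holomorphic coordinates $z$, ranging over a ball and centered at $p$, with $\Gamma(0)=0$. Choose $r_0\ge2$ so that $Q$ maps $\{|x|\ge r_0/2\}$ into a compact part of the chart, and put $\zeta=z\circ Q$ there. Then $\zeta$ is holomorphic and $\p^l\zeta=O(|x|^{-1-l})$. In these coordinates
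\begin{equation}\label{Hext}
Hv=-\Delta v-4\bp\big(\Gamma(\zeta)(\p\zeta,v)\big).
\end{equation}
Let $\chi$ be a smooth real function, equal to $0$ for $|x|\le r_0$ and to $1$ for $|x|\ge2r_0$. Through the coordinates, multiplication by $\chi$ takes $\CC^n$ valued functions to sections and sections to functions. By \eqref{Hext},
\[
V=H\chi+\chi\Delta\qquad\text{and}\qquad V'=\chi H+\Delta\chi
\]
are first order operators whose coefficients, with all their derivatives, are $O(\la x\ra^{-3})$. Here the products denote composition of operators.

Let $u$ be a Schr\"odinger map which is uniformly close to $Q$, and write $z(t,x)$ for its coordinates on $|x|\ge r_0/2$. We introduce the $\CC^n$ valued functions
\begin{gather*}
\eps=\chi(z-\zeta),\qquad q=\chi\psi,\qquad k=(\bp\chi)(z-\zeta),\\
G=4i\Gamma(z)(\p z,q),\qquad K=-4i\bp\big((\p\chi)\psi\big)-\p_tk .
\end{gather*}
The functions $k$ and $K$ are supported in $r_0\le|x|\le2r_0$. From \eqref{coord} we get
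\begin{gather}
\bp\eps=q+k,\qquad\p_t\eps=4i\p q+G-4i(\p\chi)\psi,\label{eps}\\
\p_tq-i\Delta q=\bp G+K.\label{q}
\end{gather}
We denote by $\Ca=\bp^{-1}$ the convolution with $1/(\pi x)$, and by $\CB=\p\,\Ca$ the Beurling transform.

\section{Local Decay}\label{linear}

In this section $\|\cdot\|_*$ is the norm of an operator from $L^2_\sigma$ to $H^1_{-\sigma}$.

\subsubsection*{\bfi{The free resolvent}}
For $\im\lambda\ge0$, $\lambda\ne0$, let $\CR_0(\lambda)$ be $(-\Delta-\lambda)^{-1}$ or its boundary value. Its kernel is $\frac i4H_0^{(1)}(\sqrt\lambda\,|x-x'|)$, with $\sqrt\lambda$ in the closed first quadrant. Write
\[
\tfrac i4H^{(1)}_0(s)=c_0-\tfrac1{2\pi}\log s+Y(s),\qquad Y(0)=0 .
\]
Then
\[
\CR_0(\lambda)=\ell(\lambda)\Pi+\CR_1(\lambda),\qquad\ell(\lambda)=c_0-\tfrac1{4\pi}\log\lambda .
\]
Here $\Pi g$ is the constant function $\int g\,dx$, and $\CR_1(\lambda)$ has the kernel $-\frac1{2\pi}\log|x-x'|+Y(\sqrt\lambda\,|x-x'|)$, which makes sense also for $\lambda=0$. Since $\re c_0>0$, we have $|\ell(\lambda)|\approx|\log|\lambda||$ for $|\lambda|\le\frac14$.

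\begin{proposition}\label{free}
Let $\lambda\neq0$ and $\mu$ have imaginary parts in $[0,1]$, with $|\mu|\le|\lambda|$ and $|\lambda-\mu|\le\frac18$. If $|\lambda|\le\frac14$ then
\[
\|\CR_1(\lambda)\|_*\lesssim1,\qquad\|\CR_1(\lambda)-\CR_1(\mu)\|_*\lesssim\omega(\lambda,\mu):=|\lambda-\mu|^{3/5}|\lambda|^{-11/20}.
\]
If $|\lambda|\ge\frac14$ then $\|\CR_0(\lambda)-\CR_0(\mu)\|_*\lesssim|\lambda-\mu|^{3/5}$.
\end{proposition}

\begin{proof}
In the first quadrant the standard expansions of the Hankel function give $|Y(s)|\lesssim|s|^{1/10}$ and $|Y'(s)|+|H_0^{(1)}(s)|\lesssim|s|^{-1/2}$. It follows that
\[
|Y(s)-Y(s')|\lesssim|s-s'|^{3/5}|s|^{-1/2}\qquad\text{if }|s'|\le|s|.
\]
Indeed, if $|s-s'|\ge|s|/2$ we use the bound on $Y$. If not, we use the bound on $Y'$ when $|s-s'|\le1$, and the bound $|s|^{-1/2}+|s-s'|/|s|$ when $|s-s'|\ge1$.

Since $|\sqrt\lambda-\sqrt\mu|\le|\lambda-\mu||\lambda|^{-1/2}$, the kernel of $\CR_1(\lambda)-\CR_1(\mu)$ is $O(\omega\,|x-x'|^{1/10})$. As $\sigma>\frac{11}{10}$, its Hilbert--Schmidt norm from $L^2_\sigma$ to $L^2_{-\sigma}$ is $O(\omega)$. For $|\lambda|\ge\frac14$ the same is true of $\CR_0(\lambda)-\CR_0(\mu)$, because then $|\ell(\lambda)-\ell(\mu)|\lesssim\omega$. The kernels also show that $\CR_1(\mu)$ for $|\mu|\le\frac14$, and $\CR_0(\mu)$ for $|\mu|\ge\frac18$, are uniformly bounded between these spaces.

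To gain a derivative we use
\[
\|\nabla g\|^2_{L^2_{-\sigma}}\lesssim\|g\|_{L^2_{-\sigma}}\big(\|g\|_{L^2_{-\sigma}}+\|\Delta g\|_{L^2_{-\sigma}}\big)
\]
and $-\Delta\CR_1(\lambda)=-\Delta\CR_0(\lambda)=1+\lambda\CR_0(\lambda)$. By the bounds above, the norm of $\lambda\CR_0(\lambda)-\mu\CR_0(\mu)$ from $L^2_\sigma$ to $L^2_{-\sigma}$ is $O(\la\lambda\ra\omega)$. So the differences in the statement have $\|\cdot\|_*$ norm $O(\la\lambda\ra^{1/2}\omega)$, which gives both claims about them. The bound on $\|\CR_1(\lambda)\|_*$ follows in the same way.
\end{proof}

\subsubsection*{\bfi{The resolvent of $H$}}
Let $\CR(\lambda)=(H-\lambda)^{-1}$ for $\im\lambda>0$. The definitions of $V$ and $V'$ give
\begin{equation}\label{inter}
\CR\chi=(\chi-\CR V)\CR_0,\qquad\chi\CR=\CR_0(\chi-V'\CR).
\end{equation}

\begin{proposition}\label{lap}
$\|\CR(\lambda)\|_*\lesssim1$ uniformly for $0<\im\lambda\le1$.
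\end{proposition}

\begin{proof}
For $\re\lambda\le-1$ this follows from $H\ge0$.

Suppose next that $\re\lambda$ is large and $(H-\lambda)v=F$. The function $m=\la x\ra-\frac12\log\la x\ra$ satisfies
\[
|\nabla m|\lesssim1,\qquad\nabla^2m\gtrsim\la x\ra^{-2},\qquad|\Delta m|\lesssim\la x\ra^{-1},\qquad|\Delta^2m|\lesssim\la x\ra^{-3}.
\]
Pair the equation with $\p_jm\,D_jv+\frac12(\Delta m)v$ and take the real part. The curvature of $Q^{-1}TM$ and the potential in \eqref{Hu} are $O(\la x\ra^{-4})$, so
\[
\|Dv\|_{L^2_{-1}}^2\lesssim\|F\|_{L^2_1}^2+\|v\|^2_{L^2_{-1}}+\im\lambda\,\|v\|_{L^2}\|Dv\|_{L^2}.
\]
Pairing with $v$ gives $\im\lambda\,\|v\|_{L^2}^2\le|(F,v)|$ and $\|Dv\|_{L^2}^2\lesssim|\lambda|\|v\|_{L^2}^2+|(F,v)|$. Hence the last term above is $O(|\lambda|^{1/2}\|F\|_{L^2_1}\|v\|_{L^2_{-1}})$. Pairing with $\la x\ra^{-2}v$ gives
\[
\re\lambda\,\|v\|^2_{L^2_{-1}}\lesssim\|Dv\|^2_{L^2_{-1}}+\|v\|^2_{L^2_{-1}}+\|F\|^2_{L^2}.
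\]
For large $\re\lambda$ these inequalities imply $\|v\|_{H^1_{-1}}\lesssim\|F\|_{L^2_1}$, which is more than we need.

For bounded $\lambda$ we argue by contradiction, following Agmon \cite{Ag}. If the bound fails, elliptic regularity provides $\lambda_l\to\lambda_*\ge0$ and $v_l=\CR(\lambda_l)F_l$ such that $\|v_l\|_{L^2_{-\sigma}}=1$, $F_l\to0$ in $L^2_\sigma$, and $v_l\rightharpoonup v$ in $H^2_{-\sigma}$. The limit solves $Hv=\lambda_*v$. By \eqref{inter},
\[
\chi v_l=\CR_0(\lambda_l)g_l,\qquad g_l=\chi F_l-V'v_l .
\]
Since $2\sigma<3$, the operator $V':H^2_{-\sigma}\to L^2_\sigma$ is compact. Thus $g_l\to g=-V'v$ in $L^2_\sigma$.

Let $\lambda_*=0$. By Proposition \ref{free}, $\CR_1(\lambda_l)g_l\to\CR_1(0)g$. The constants $\ell(\lambda_l)\Pi g_l$ are therefore bounded, and we may assume that they converge to some $c$. In particular $\int g\,dx=0$. With Rellich's theorem on compact sets we find that $v_l\to v$ in $L^2_{-\sigma}$, so $v\ne0$. Moreover
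\[
\chi v(x)=c-\frac1{2\pi}\int\log\frac{|x-x'|}{\la x\ra}\,g(x')\,dx'.
\]
The logarithm is $O\big(\log(2+|x'|)+\mathbf 1_{|x-x'|<1}|\log|x-x'||\big)$, so $v$ is bounded. This contradicts Proposition \ref{nores}.

Let $\lambda_*>0$. Again $v_l\to v\ne0$ in $L^2_{-\sigma}$, and now $\chi v=\CR_0(\lambda_*)g$. We have
\[
\im(\CR_0(\lambda_l)g_l,g_l)=\im\lambda_l\,\|\chi v_l\|^2_{L^2}\lesssim|(F_l,v_l)|\to0 ,
\]
so $\hat g$ vanishes on the circle $|\xi|^2=\lambda_*$. For such $g$, Agmon's theorem \cite[Theorem 3.2]{Ag} states that $g\in L^2_\gamma$ with $\gamma>\frac12$ implies $\CR_0(\lambda_*)g\in H^2_{\gamma-1}$. Since $V'$ gains three powers of $\la x\ra$, iteration puts $v$ in every $H^2_\gamma$. A function with this decay which satisfies $|(\Delta+\lambda_*)v|\lesssim|x|^{-3}(|v|+|\nabla v|)$ near infinity vanishes near infinity \cite[Theorem 17.2.8]{Ho}. That theorem is proved by a Carleman inequality for $\Delta+\lambda_*$, so it applies to vector valued functions as well. Unique continuation \cite{Ar} now gives $v=0$, a contradiction.
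\end{proof}

\subsubsection*{\bfi{The flow of $H$}}
The next estimate is the main linear result. It is false for $-\Delta$ in place of $H$.

\begin{theorem}\label{ld}
If $\p_t\Psi+iH\Psi=F$ for $t\ge0$ and $\Psi(0)=0$, then
\[
\|w\Psi\|_{L^2_tH^3_{-\sigma}}\lesssim\|wF\|_{L^2_tH^2_\sigma}.
\]
\end{theorem}

\begin{proof}
By commuting with $H$ and using elliptic regularity, it suffices to prove the estimate with $H^1_{-\sigma}$ and $L^2_\sigma$ in place of $H^3_{-\sigma}$ and $H^2_\sigma$.

We first estimate the modulus of continuity of $\CR$. Insert $1=(1-\chi^2)+\chi^2$ in the formula $\CR(\lambda)-\CR(\mu)=(\lambda-\mu)\CR(\lambda)\CR(\mu)$ and apply \eqref{inter}. The result is
\begin{equation}\label{vodev}
\begin{aligned}
\CR(\lambda)-\CR(\mu)={}&(\lambda-\mu)\CR(\lambda)(1-\chi^2)\CR(\mu)\\
&+\big(\chi-\CR(\lambda)V\big)\big(\CR_0(\lambda)-\CR_0(\mu)\big)\big(\chi-V'\CR(\mu)\big).
\end{aligned}
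\end{equation}
This identity is due to Vodev \cite{Vo}, and it was applied at low energy in the plane by Christiansen and Datchev \cite{CD}. By Proposition \ref{lap}, the operator $\chi-\CR V$ is uniformly bounded on $H^1_{-\sigma}$, and $\chi-V'\CR$ is uniformly bounded on $L^2_\sigma$. For $|\lambda|\le\frac14$ we also have, from \eqref{inter},
\[
\ell\,(\chi-\CR V)\Pi=\CR\chi-(\chi-\CR V)\CR_1,\qquad
\ell\,\Pi(\chi-V'\CR)=\chi\CR-\CR_1(\chi-V'\CR).
\]
The right hand sides are bounded, so $(\chi-\CR V)\Pi$ and $\Pi(\chi-V'\CR)$ have norm $O(1/|\ell|)$. Note that $\Pi=\Pi\varphi\Pi$ if $\varphi\in C_0^\infty$ has integral one. For $\lambda,\mu$ as in Proposition \ref{free}, with positive imaginary parts, \eqref{vodev} therefore yields
\begin{equation}\label{modulus}
\|\CR(\lambda)-\CR(\mu)\|_*\lesssim
\begin{cases}
\omega(\lambda,\mu)+\dfrac{|\ell(\lambda)-\ell(\mu)|}{\log^2|\lambda|},&|\lambda|\le\frac14,\\[2mm]
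|\lambda-\mu|^{3/5},&|\lambda|\ge\frac14.
\end{cases}
\end{equation}
In particular $\CR$ extends continuously to $\RR\setminus\{0\}$, where \eqref{modulus} continues to hold.

Let $\kappa(s)=s^{-2}\log^2|s|$ for $|s|\le\frac18$, and $\kappa(s)=0$ otherwise. We claim that
\begin{equation}\label{gag}
\sup_{l\in\mathbb Z}\int_l^{l+1}\!\!\int_\RR\|\CR(\lambda)-\CR(\mu)\|_*^2\,\kappa(\lambda-\mu)\,d\mu\,d\lambda<\infty .
\end{equation}
Away from the origin this holds because $\frac35>\frac12$. Near the origin we may assume $|\mu|\le|\lambda|\le\frac14$ by symmetry, and we integrate first in $\mu$. The term $\omega$ contributes $O(|\lambda|^{-9/10}\log^2|\lambda|)$. The difference $|\ell(\lambda)-\ell(\mu)|$ is $O(|\lambda-\mu|/|\lambda|)$ if $|\lambda-\mu|\le|\lambda|/2$, and $O(1+\log|\lambda/\mu|)$ otherwise. So the second term in \eqref{modulus} contributes $O(|\lambda|^{-1}\log^{-2}|\lambda|)$. Both contributions are integrable, and \eqref{gag} follows.

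Extend $F$ and $\Psi$ by zero to $t<0$, and put $\hat F(\lambda)=\int e^{i\lambda t}F\,dt$. Then $\hat\Psi=-i\CR\hat F$ for $\im\lambda>0$. By Proposition \ref{lap} and Plancherel's theorem, $\Psi\in L^2_tH^1_{-\sigma}$ and the formula persists on the real axis. Since $1+\int|e^{its}-1|^2\kappa(s)ds\approx w(t)^2$, every Hilbert space valued function $\Phi$ satisfies
\begin{equation}\label{planch}
\|w\Phi\|_{L^2}^2\approx\|\hat\Phi\|_{L^2}^2+\iint\|\hat\Phi(\lambda)-\hat\Phi(\mu)\|^2\kappa(\lambda-\mu)\,d\mu\,d\lambda .
\end{equation}
We also have
\begin{equation}\label{amalgam}
\Big(\sum_l\sup_{[l,l+1]}\|\hat F\|^2\Big)^{1/2}\lesssim\sum_m\|F\|_{L^2(m,m+1)}\lesssim\|wF\|_{L^2}.
\end{equation}
For the first inequality, translate each unit piece of $F$ to $[0,1]$ and note that its transform then lies in $H^1(\RR)$. The second holds because $1/w\in L^2$. Finally
\[
\|\hat\Psi(\lambda)-\hat\Psi(\mu)\|\lesssim\|\hat F(\lambda)-\hat F(\mu)\|+\|\CR(\lambda)-\CR(\mu)\|_*\|\hat F(\lambda)\|,
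\]
and the theorem follows from \eqref{gag}, \eqref{planch} and \eqref{amalgam}.
\end{proof}

\subsubsection*{\bfi{The free flow}}
The radiation produces sources at distance $t$ from the origin, which are too spread out for Theorem \ref{ld}. We handle them with the first estimate below, in which the gradient is essential.

\begin{proposition}\label{flow}
For all $s,t\in\RR$,
\begin{align}
\big\|\la t\ra^\beta\nabla e^{i(t-s)\Delta}g\big\|_{L^2_tH^3_{-\sigma}}&\lesssim\la s\ra^\beta\|g\|_{H^4}+\|g\|_{H^3_\beta},\label{F1}\\
\big\|\la x\ra^{1/4}e^{it\Delta}g\big\|_{L^\infty}&\lesssim\|g\|_{H^3_\beta}.\label{F2}
\end{align}
If $g$ is supported in $|x|\le2r_0$, then
\begin{equation}\label{F3}
\big\|\la x\ra\,\Ca e^{it\Delta}g\big\|_{L^\infty}\lesssim\|g\|_{L^\infty}.
\end{equation}
\end{proposition}

\begin{proof}
In two dimensions, Plancherel's theorem in $t$ gives
\[
\sup_x\|e^{it\Delta}g(x)\|_{L^2_t}\lesssim\|g\|_{L^2}.
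\]
Since $\sigma>1$ and $\la t\ra^\beta\lesssim\la s\ra^\beta+|t-s|^\beta$, this reduces \eqref{F1} to
\begin{equation}\label{F4}
\big\||t|^\beta\nabla e^{it\Delta}g\big\|_{L^2_tL^2_{-\sigma}}\lesssim\|g\|_{L^2_\beta}.
\end{equation}
Let $r\ge1$ and let $\|\cdot\|_r$ be the norm of $L^2(\RR\times\{|x|<r\})$. If $g$ has frequency $|\xi|\approx\mu$, the preceding bound and the usual local smoothing estimate give
\[
\|e^{it\Delta}g\|_r\lesssim A\|g\|_{L^2},\qquad A=\min\big(r,(r/\mu)^{1/2}\big).
\]
Let $P_\mu$ be the Littlewood--Paley projections. Then $\|\nabla e^{it\Delta}P_\mu g\|_r\lesssim\mu A\|g\|_{L^2}$. Bernstein's inequality gives $\|xP_\mu g\|_{L^2}\lesssim(1+\mu^{-0.01})\|g\|_{L^2_1}$. From the identity $2it\nabla e^{it\Delta}=e^{it\Delta}x-xe^{it\Delta}$ we obtain
\[
\|t\nabla e^{it\Delta}P_\mu g\|_r\lesssim Ar(1+\mu^{-0.01})\|g\|_{L^2_1}.
\]
Interpolation between the two bounds yields
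\[
\||t|^\beta\nabla e^{it\Delta}P_\mu g\|_r\lesssim A\mu^{1-\beta}r^\beta(1+\mu^{-0.01})\|g\|_{L^2_\beta}.
\]
As $\beta>\frac12$, the sum over dyadic $\mu$ is dominated by $\mu\approx1/r$ and is $O(r^{2\beta+0.01})$. Since $2\beta+0.01<\sigma$, we can sum over dyadic $r$ to get \eqref{F4}.

The $L^{4/3}\to L^4$ dispersive estimate and Sobolev's inequality give $|e^{it\Delta}g|\lesssim\la t\ra^{-1/2}\|g\|_{H^3_\beta}$. The commutation identity and interpolation give $\|e^{it\Delta}g\|_{H^2_{1/2}}\lesssim\la t\ra^{1/2}\|g\|_{H^3_{1/2}}$, and so $|e^{it\Delta}g|\lesssim\la t\ra^{1/2}\la x\ra^{-1/2}\|g\|_{H^3_\beta}$. The geometric mean of these two bounds is \eqref{F2}.

For $t\ne0$ the operator $\Ca e^{it\Delta}$ is the convolution with $(1-e^{i|x|^2/4t})/(\pi x)$, because this function tends to zero at infinity and its $\bp$ derivative is the Schr\"odinger kernel. This proves \eqref{F3}.
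\end{proof}

\section{Schr\"odinger Maps near a Rational Curve}\label{nonlinear}

We use the local theory in the following form \cite{Mc}. If $N$ is a large integer and $\nabla u_0\in H^N$, then (SM) has a unique solution with data $u_0$ and $\nabla u\in L^\infty_tH^N$, on a time interval that depends only on $\|\nabla u_0\|_{H^N}$. Higher regularity of the data persists.

\begin{theorem}\label{main}
There is an even integer $N$ with the following property. Let $M$ be a compact K\"ahler manifold, $Q$ a very free rational curve in $M$, and $p=Q(\infty)$. Then there are $\delta_0,C>0$ such that, whenever $u_0:\RR^2\to M$ satisfies
\[
\delta:=\|u_0-Q\|_{H^{N+1}}+\|\la x\ra(u_0-Q)\|_{H^1}\le\delta_0,
\]
the solution of \textup{(SM)} with data $u_0$ exists for all $t\ge0$ and
\begin{equation}\label{stab}
\sup_{t\ge0}\|u(t)-Q\|_{H^{N+1}}\le C\delta .
\end{equation}
Moreover there exist a rational curve $Q_+$ with $|Q_+-Q|\le C\delta\la x\ra^{-2}$ and a function $v_+\in H^{N+1}(\RR^2,T_pM)$ such that
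\begin{equation}\label{scat}
\lim_{t\to\infty}\big\|u(t)-Q_+-e^{it\Delta}v_+\big\|_{H^N}=0 .
\end{equation}
\end{theorem}

\subsection*{Remarks}
1) In \eqref{scat} the space $T_pM$ is a subspace of $\RR^L$, on which $i$ acts as $J(p)$.

2) The same conclusions hold for negative times, since $u(-t,\bar x)$ is a Schr\"odinger map into $(M,h,-J)$.

3) Smallness of $u_0-Q$ in the energy norm alone would not suffice, by \cite{BT,MRR,Pe}.

\begin{proof}
We assume until the end of step 6 that $u_0-Q\in C_0^\infty$. Let $u$ be the smooth solution on an interval $[0,T_*]$. The second equation in \eqref{psi} is a linear Schr\"odinger equation for $\psi$ whose coefficients have bounded derivatives. Weighted energy estimates show that $\psi(t)$ is a Schwartz function, and by the first equation so is $u(t)-Q$.

For dyadic $T\ge1$ let $I_T=\{t\in[0,T_*]:T\le1+t<2T\}$. As long as $u$ is uniformly close to $Q$ we may use the notation of section \ref{system}. Put
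\[
a(t)=\|\psi(t)\|_{H^3_{-\sigma}},\qquad f(t)=\|q(t)\|_{L^\infty}+\|\CB q(t)\|_{L^\infty},
\]
and
\begin{align*}
X={}&\delta+\|wa\|_{L^2(0,T_*)}+\sup_TT^{0.45}\|f\|_{L^2(I_T)}+\sup_{t\le T_*}\|\nabla(u-Q)\|_{H^N}\\
&+\sup_{t\le T_*}\Big(\|\la x\ra^{1/4}(u-Q)\|_{L^\infty}+\sup_{r\ge1}\|u-Q\|_{L^2(r<|x|<2r)}\Big).
\end{align*}
We shall prove that, if $X$ is small, then
\begin{equation}\label{boot}
X\lesssim\delta+X^2
\end{equation}
uniformly in $T_*$. Observe that $\|a\|_{L^1}$, $\|f\|_{L^2}$ and $\|\psi\|_{L^\infty_tH^N}$ are $O(X)$, and that $\|\nabla u\|_{H^N}\lesssim1$.

Below, $\eta>0$ may change from line to line and can be made as small as we wish by the choice of $N$. We use the interpolation inequalities
\begin{equation}\label{interp}
\|g\|_{C^5(B)}\lesssim\|g\|_{L^\infty(B)}^{1-\eta}\|g\|_{H^N(B)}^\eta,\qquad
\sum_{l\le5}\|\varrho^{1-\eta}\nabla^lg\|_{L^2}\lesssim\|\varrho g\|_{L^2}^{1-\eta}\|g\|_{H^N}^\eta .
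\end{equation}
Here $B$ is a unit disc, and $\varrho$ is any weight that varies by a bounded factor on unit discs. The second inequality follows from interpolation on each disc and H\"older's inequality. It shows in particular that $\|u_0-Q\|_{H^5_{0.99}}\lesssim\delta$.

\subsubsection*{\bfi{1. Splitting the nonlinearity}}
By \eqref{interp}, $|\nabla^l(u-Q)|\lesssim X\la x\ra^{-2/9}$ for $l\le5$. By \eqref{eps}, $\p\eps=\CB q+\CB k$. Hence on the support of $\chi$
\[
\p z=\p\zeta+\rho+\CB q,\qquad\rho=\CB k+\p\big((1-\chi)(z-\zeta)\big).
\]
Since $k$ has compact support, $|\nabla^l\rho|\lesssim X\la x\ra^{-2}$ for $l\le3$. In particular
\begin{equation}\label{grad}
|\nabla u|\lesssim\la x\ra^{-2}+f(t)\qquad\text{on }\RR^2 .
\end{equation}
Write $G=G_0+G_1+G_2$, where
\begin{gather*}
G_0=4i\Gamma(\zeta)(\p\zeta,q),\qquad G_2=4i\Gamma(z)(\CB q,q),\\
G_1=4i\big(\Gamma(z)-\Gamma(\zeta)\big)(\p\zeta,q)+4i\Gamma(z)(\rho,q).
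\end{gather*}
Recall that $\Gamma(0)=0$. The coefficient of $q$ in $G_1$ and its first three derivatives are thus $O(X\la x\ra^{-20/9})$. As $2\sigma=\frac{20}9$, we conclude that
\begin{equation}\label{loc}
\|G_0\|_{H^3_\sigma}+\|K\|_{H^2}\lesssim a(t),\qquad\|G_1\|_{H^3_\sigma}\lesssim Xa(t).
\end{equation}

\subsubsection*{\bfi{2. Energy estimates}}
By \eqref{psi}, $\|\psi\|_{L^2}$ is conserved and $\frac d{dt}\|\la x\ra\psi\|_{L^2}\lesssim\|D\psi\|_{L^2}$. Hence
\begin{equation}\label{weight}
\|\la x\ra\psi(t)\|_{L^2}\lesssim X\la t\ra .
\end{equation}
Since $\|\nabla u\|_{H^N}\lesssim1$, the expressions $H_u^{N/2}\psi$ and $(-\Delta)^{N/2}\psi$ differ by $O(\|\psi\|_{H^{N-1}})$ in $L^2$. So $\|\psi\|_{H^N}\approx\|\psi\|_{L^2}+\|H_u^{N/2}\psi\|_{L^2}$. Furthermore
\[
\frac d{dt}\|H_u^{N/2}\psi\|_{L^2}\le\big\|[D_t,H_u^{N/2}]\psi\big\|_{L^2}.
\]
We have $[D_t,D_j]=R(4i\CD\psi,\p_ju)$. The commutator is therefore a sum of products, with coefficients that are smooth functions of $u$, of two factors $\psi$ and at least one factor $\nabla u$. At most $N$ derivatives are distributed among these factors. By the Gagliardo--Nirenberg--Moser inequality, its $L^2$ norm on a unit disc $B$ is at most a constant times
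\[
\|\psi\|_{L^\infty(B)}\|\nabla u\|_{L^\infty(B)}\|\psi\|_{H^N(B)}+\|\psi\|^2_{L^\infty(B)}\|\nabla u\|_{H^N(B)}.
\]
We use \eqref{grad} and $|\psi|\lesssim\min(\la x\ra^\sigma a,\,a+f)$, and take the square sum over a cover of the plane by discs. This gives
\[
\frac d{dt}\|H_u^{N/2}\psi\|_{L^2}\lesssim Xa+a^2+f^2 ,
\]
and consequently
\begin{equation}\label{energy}
\sup_t\|\psi(t)\|_{H^N}\lesssim\delta+X^2 .
\end{equation}

\subsubsection*{\bfi{3. The cubic term}}
We have $|G_2|\lesssim f\,|z||q|$ and $\|G_2\|_{H^N}\lesssim X^2$. On the support of $\chi$, the function $z$ is $O(\la x\ra^{-1/4})$ and has $L^2$ norm $O(1)$ on each dyadic annulus. Let $t\in I_T$, $r\ge T$ and $0\le b\le1$. We treat the regions $|x|\le r$ and $|x|\ge r$ separately, using \eqref{weight} in the second. The result is
\begin{align*}
\|(T+|x|)^bG_2\|_{L^2}&\lesssim r^b(\log2r)^{1/2}f^2+r^{b-5/4}XTf,\\
\|G_2\|_{L^1}&\lesssim(\log2r)^{1/2}Xf+r^{-1}XTf .
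\end{align*}
By the definition of $X$, $\int_{I_T}f^2\,dt\le X^2T^{-0.9}$ and $\int_{I_T}f\,dt\le XT^{0.05}$. Taking $b=0$, $r=T^2$ and applying \eqref{interp}, we get
\begin{equation}\label{cubic1}
\|G_2\|_{L^1(I_T,H^1)}\lesssim X^2T^{-0.9+\eta},\qquad\|G_2\|_{L^1(I_T,L^1)}\lesssim X^2T^{0.05+\eta}.
\end{equation}
Taking $b=0.52$ and $r=T^{3/2}$, we get
\[
\int_{I_T}\|(T+|x|)^{0.52}G_2\|_{L^2}\,dt\lesssim X^2\big(T^{-0.12}\log2T+T^{-0.045}\big).
\]
We apply \eqref{interp} again, at the cost of a factor $T^\eta$, and sum over $T$. Since $\beta<0.52$, this proves
\begin{equation}\label{cubic2}
\int_0^{T_*}\Big(\la t\ra^\beta\|G_2\|_{H^4}+\|G_2\|_{H^3_\beta}\Big)dt\lesssim X^2 .
\end{equation}

\subsubsection*{\bfi{4. Local decay}}
For $y\in M$ near $Q(x)$, choose complex linear isomorphisms $U(x,y):T_yM\to T_{Q(x)}M$ which depend smoothly on $(x,y)$, equal the identity for $y=Q(x)$, and preserve coordinates for $|x|\ge r_0$. One obtains them by patching parallel transport and the coordinate identification with a cutoff in $x$. Then $\Psi=U(x,u)\psi$ is a section of the fixed bundle $Q^{-1}TM$, and $\|\Psi\|_{H^3_{-\sigma}}\approx a$. We claim that
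\begin{equation}\label{Psi}
\p_t\Psi+iH\Psi=F+\chi\bp G_2,\qquad\|F\|_{H^2_\sigma}\lesssim Xa(t).
\end{equation}
For $|x|>2r_0$ we have $\Psi=q$, and \eqref{Hext} and \eqref{q} give $F=\bp G_1$, to which \eqref{loc} applies. For $|x|<3r_0$ we conjugate \eqref{psi} by $U$. The operators $UD_jU^{-1}$ differ from the covariant derivatives along $Q$ by smooth functions of $(x,u,\nabla u)$ which vanish at $(x,Q,\nabla Q)$. The operator $UD_tU^{-1}$ differs from $\p_t$ by a term linear in $\p_tu$. Hence $\p_t\Psi+iH\Psi$ is a first order operator applied to $\Psi$, with coefficients of size $O(X)$ in $C^2$. The same is true of $\chi\bp G_2$ in this region, since $\|\CB q\|_{C^3}\lesssim X$. This proves \eqref{Psi}.

Set
\[
g(t)=\int_0^te^{i(t-s)\Delta}G_2(s)\,ds,\qquad v=\bp\big(e^{it\Delta}\eps(0)+g\big).
\]
By \eqref{F1}, \eqref{cubic2} and Minkowski's inequality, $\|wv\|_{L^2_tH^3_{-\sigma}}\lesssim\delta+X^2$. The section $\Psi_0=\Psi(0)-\chi v(0)$ is supported in $|x|\le2r_0$ and is $O(\delta)$ in $H^4$. Fix $\theta\in C_0^\infty(\RR)$ with $\theta(0)=1$. Then $\Psi-\chi v-\theta(t)\Psi_0$ vanishes at $t=0$, and
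\[
(\p_t+iH)(\Psi-\chi v-\theta\Psi_0)=F-iVv-(\theta'+i\theta H)\Psi_0 .
\]
The operator $V$ maps $H^3_{-\sigma}$ to $H^2_\sigma$. We extend the right hand side by zero beyond $T_*$ and apply Theorem \ref{ld} to obtain
\begin{equation}\label{decay}
\|a\|_{L^1}\lesssim\|wa\|_{L^2}\lesssim\delta+X^2 .
\end{equation}

\subsubsection*{\bfi{5. Uniform decay}}
By \eqref{eps} and \eqref{q},
\[
q=e^{it\Delta}\big(\bp\eps(0)-k(0)\big)+\int_0^te^{i(t-s)\Delta}\big(\bp G_0+\bp G_1+K\big)ds+\bp g .
\]
The first term is $O(\delta\la t\ra^{-0.98})$ in $L^\infty$, by the dispersive estimate from $L^{100/99}\supset L^2_{0.99}$ to $L^{100}$ and Sobolev's inequality.

Since $L^2_\sigma\subset L^1$, \eqref{loc} bounds the second term in $L^\infty$ by a constant times $\int_0^t\la t-s\ra^{-1}a(s)\,ds$. We split this integral at $1+s=T/2$. Its norm in $L^2(I_T)$ is then at most a constant times
\[
T^{-1/2}\|a\|_{L^1}+\log(2T)\,\|a\|_{L^2(1+s\ge T/2)}\lesssim T^{-1/2}\|wa\|_{L^2}.
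\]

For the third term, consider the contribution of $s\in I_S$ to the norm of $g$ in $L^2(I_T,L^\infty)$, where $S\le T$. A Strichartz estimate close to the endpoint and the first bound in \eqref{cubic1} show that it is $O(X^2T^\eta S^{-0.9})$. If $S\le T/4$, the $L^1\to L^\infty$ estimate and the second bound in \eqref{cubic1} show that it is also $O(X^2T^{\eta-1/2}S^{0.05})$. The geometric mean with weights $\frac1{19}$ and $\frac{18}{19}$ is $O(X^2T^{\eta-9/19})$, and the first bound alone gives this if $S>T/4$. Summing over $S$ costs a logarithm. Since $\|g\|_{H^N}\lesssim X^2T$ on $I_T$, \eqref{interp} gives the same estimate for $\bp g$.

As $\frac9{19}>0.47$, we have shown that $\|q\|_{L^2(I_T,L^\infty)}\lesssim(\delta+X^2)T^{-0.47}$. For a large exponent $r<\infty$,
\[
\|\CB q\|_{L^\infty}\lesssim\|q\|_{W^{1,r}}\lesssim\|q\|_{L^\infty}^{1-\eta}\|q\|_{H^N}^\eta .
\]
With \eqref{energy} we conclude that
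\begin{equation}\label{unif}
\|f\|_{L^2(I_T)}\lesssim(\delta+X^2)T^{-0.45}.
\end{equation}

\subsubsection*{\bfi{6. Recovering the map}}
For $|x|\le3r_0$ we have $|\p_tu|\lesssim a(t)$ by \eqref{psi}. So \eqref{decay} gives $|u-Q|\lesssim\delta+X^2$ there, and the same bound holds for $k$. In the exterior we use $\eps=\Ca q+\Ca k$ and Duhamel's formula for \eqref{q}:
\begin{align*}
\eps(t)={}&e^{it\Delta}\eps(0)+\int_0^te^{i(t-s)\Delta}G\,ds\\
&+\Ca k(t)-\Ca e^{it\Delta}k(0)+\int_0^t\Ca e^{i(t-s)\Delta}K\,ds .
\end{align*}
By \eqref{loc}, \eqref{cubic2} and \eqref{decay},
\begin{equation}\label{G}
\|G\|_{L^1_tH^3_\beta}+\|K\|_{L^1_tH^2}\lesssim\delta+X^2 .
\end{equation}
Hence the first line is $O(\delta+X^2)$ in $L^2$, and by \eqref{F2} it is $O((\delta+X^2)\la x\ra^{-1/4})$ pointwise. By \eqref{F3} the second line is $O((\delta+X^2)\la x\ra^{-1})$. This bounds the last two terms in $X$ by a constant times $\delta+X^2$.

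In any holomorphic chart of $M$, the $\bp$ derivative of the difference between the coordinates of $u$ and of $Q$ is $\psi$. We apply interior elliptic estimates on finitely many small discs covering $|x|\le3r_0$, and use $\bp\eps=q+k$ outside. Together with \eqref{energy} this gives
\[
\|\nabla(u-Q)\|_{H^N}\lesssim\|\psi\|_{H^N}+\|u-Q\|_{L^\infty}\lesssim\delta+X^2 .
\]
In view of \eqref{decay} and \eqref{unif}, the proof of \eqref{boot} is complete.

The quantity $X$ is continuous in $T_*$ and is $O(\delta)$ at $T_*=0$. If $\delta_0$ is small, then $X\lesssim\delta$ throughout the lifespan, and the local theory shows that $u$ is global.

For general $u_0$, approximate $u_0-Q$ by $C_0^\infty$ functions in the norm which defines $\delta$, add $Q$, and project onto $M$. The resulting solutions and their time derivatives are bounded in $H^{N-1}_{\rm loc}$, so a subsequence converges locally to the solution with data $u_0$. By lower semicontinuity this solution satisfies $X\lesssim\delta$ and \eqref{G} on $[0,\infty)$. Only these bounds are used from here on.

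\subsubsection*{\bfi{7. The limiting curve}}
Since $\|\p_tu\|_{H^2_{-\sigma}}\lesssim a\in L^1$, the maps $u(t)$ converge locally in $H^2$ to a map $Q_+$. It is holomorphic, because $a(t)\to0$ along a sequence. It satisfies $|Q_+-Q|\lesssim\delta\la x\ra^{-1/4}$, so it extends to a rational curve with $Q_+(\infty)=p$. Let $\zeta_+=z\circ Q_+$ and $k_\infty=(\bp\chi)(\zeta_+-\zeta)$. Then $\chi(\zeta_+-\zeta)=\Ca k_\infty$. The bound $|Q_+-Q|\lesssim\delta\la x\ra^{-2}$ will follow once we show that $\int k_\infty\,dx=0$.

For $0<\tau<\frac14$ let $\tilde q=\int_0^\infty e^{-\tau t}q\,dt$, and define $\tilde G$ and $\tilde K$ in the same way. By \eqref{q},
\[
i\tilde q=\CR_0(i\tau)\bp\big(\eps(0)+\tilde G\big)+\big(\ell(i\tau)\Pi+\CR_1(i\tau)\big)\big(\tilde K-k(0)\big).
\]
As $\tau\to0$, the left hand side is bounded in $L^2_{\rm loc}$ because $a\in L^1$. So is the first term on the right, because $\CR_0(i\tau)\bp$ has a kernel of size $O(|x-x'|^{-1})$ and $\tilde G$ is bounded in $L^2_\beta$. So is the term containing $\CR_1$, by Proposition \ref{free}. Since $|\ell(i\tau)|\to\infty$, it follows that $\int(\tilde K-k(0))\,dx\to0$. On the other hand $\int K\,dx=-\frac d{dt}\int k\,dx$, so this limit equals $-\int k_\infty\,dx$.

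\subsubsection*{\bfi{8. Scattering}}
Put $\eps_+=\chi(z-\zeta_+)$ and $k_+=k-k_\infty$. By step 7, $\|\eps_+(0)\|_{L^2}\lesssim\delta$. By \eqref{eps},
\[
\p_t\eps_+-i\Delta\eps_+=G-4i(\p\chi)\psi-4i\p k_+ .
\]
The first two terms on the right are $O(\delta)$ in $L^1_tL^2$. For the third we claim that
\begin{equation}\label{tail}
\Big\|\int_{t_1}^{t_2}e^{-is\Delta}\p k_+\,ds\Big\|_{L^2}^2\lesssim\int_{t_1}^\infty w^2a^2\,ds,\qquad0\le t_1<t_2 .
\end{equation}
Let $A(t)=\int_t^\infty a\,ds$. In $L^1\cap L^2$ we have $k_+=O(A)$ and $\p_tk_+=O(a)$. We must estimate $\xi\int_{t_1}^{t_2}e^{is|\xi|^2}\hat k_+(s,\xi)\,ds$ in $L^2$. On $|\xi|\ge1$, an integration by parts in $s$ gives the bound $A(t_1)$. On $|\xi|\le1$, set $\tau=|\xi|^{-2}$ and integrate by parts only where $s\ge\tau$. This gives the pointwise bound
\[
|\xi|^{-1}\Big(A(\max(t_1,\tau))+\frac1\tau\int_{t_1}^{\max(t_1,\tau)}A\,ds\Big).
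\]
In polar coordinates $|\xi|^{-2}d\xi$ becomes $\pi\,d\tau/\tau$. By the Cauchy--Schwarz inequality, the left hand side of \eqref{tail} is thus at most a constant times
\[
A(t_1)^2\log(2+t_1)+\int_{t_1}^\infty\frac{A(s)^2}{2+s}\,ds .
\]
The first term is at most $\int_{t_1}^\infty w^2a^2\,ds$, since $\int_{t_1}^\infty w^{-2}ds=1/\log(2+t_1)$. In particular $A^2\log(2+s)$ vanishes at infinity. Integrating by parts, we find
\[
\int_{t_1}^\infty\frac{A^2}{2+s}\,ds\le2\int_{t_1}^\infty Aa\log(2+s)\,ds\le2\Big(\int_{t_1}^\infty\frac{A^2}{2+s}\,ds\Big)^{1/2}\Big(\int_{t_1}^\infty w^2a^2\,ds\Big)^{1/2}.
\]
The same computation on finite intervals shows that the left hand side is finite, and \eqref{tail} follows.

Consequently $\sup_t\|\eps_+(t)\|_{L^2}\lesssim\delta$. With $X\lesssim\delta$ and step 7 this proves \eqref{stab}. Moreover $e^{-it\Delta}\eps_+(t)$ converges in $L^2$ to some $v_+$. It is bounded in $H^{N+1}$, so $v_+\in H^{N+1}$ and the convergence holds in $H^N$. In particular $\|\eps_+(t)\|_{L^\infty}\to0$.

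Identify $\CC^n$ with $T_pM$ by means of the chart. For $|x|\ge2r_0$,
\[
u-Q_+=\eps_++O\big((|\eps_+|+|x|^{-1})|\eps_+|\big),
\]
and the error tends to zero in $L^2$. For $|x|\le2r_0$, both $u-Q_+$ and $\eps_+$ tend to zero uniformly. This gives \eqref{scat} in $L^2$, and interpolation with the $H^{N+1}$ bound gives it in $H^N$.
\end{proof}

\section{Epilogue}\label{epilogue}

We return to the sphere, which may carry any smooth Riemannian metric. A finite energy harmonic map $\RR^2\to\Sp^2$ extends smoothly across infinity \cite{SU}, and a harmonic map between two-spheres is holomorphic or antiholomorphic \cite{EW}. The reflection $x\to\bar x$ preserves (SM) and interchanges the two cases. A holomorphic map of degree $d\ge1$ has $Q^{-1}T\Sp^2=\mathcal O(2d)$, so it is very free. If $d=1$, then $Q^{-1}\circ Q_+$ is a M\"obius transformation which is tangent to the identity at infinity, hence a translation. We have proved the following.

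\begin{nthm}
Let $Q:\RR^2\to\Sp^2$ be any nonconstant harmonic map of finite energy. If $\delta=\|u_0-Q\|_{H^{N+1}}+\|\la x\ra(u_0-Q)\|_{H^1}$ is small enough, then the Schr\"odinger map with data $u_0$ is global. It satisfies \eqref{stab} and \eqref{scat}, where $Q_+$ is a harmonic map with $|Q_+-Q|\lesssim\delta\la x\ra^{-2}$. If $Q$ has degree $\pm1$, then $Q_+=Q(\cdot-x_+)$ for some $x_+\in\RR^2$.
\end{nthm}

\subsection*{Remarks}
1) The tangent bundle of $\CC\PP^n$ is ample. Theorem \ref{main} therefore applies to every nonconstant holomorphic sphere in $\CC\PP^n$, for every K\"ahler metric. Very free curves exist in all Fano manifolds \cite{Ko}, and in particular in the compact Hermitian symmetric spaces with trivial first cohomology, for which weak solutions were constructed in \cite{NSVZ}.

2) If some $d_l\le0$, then $H$ has a bounded zero mode and the proof of Proposition \ref{lap} fails. We do not know whether such curves are stable.

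3) Our hypotheses on the regularity and decay of the perturbation are stronger than those of the equivariant theorems in \cite{GKT,GNT,BT,BPT}. We have not tried to minimize $N$, and $\delta_0$ depends on $Q$ through a compactness argument. The behavior without symmetry of perturbations that are small only in energy, or that are large, is not addressed here.

\end{document}
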